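\documentclass[10pt]{article}
\usepackage{amsfonts,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}
\def\R{\mathbb R}
\def\M{\mathcal M}
\def\Nm{\tilde N_-}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}

\title{Non radial singularities of Pucci supersolutions and the optimal exponent in the weak Harnack inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We ask whether the radial fundamental solution is the most singular positive supersolution of a uniformly elliptic equation in nondivergence form with ellipticity ratio $K$. In the plane the answer is yes: the Krylov--Safonov weak Harnack inequality holds in $L^q$ exactly for $q<2/(K-1)$. In every dimension $N\geq3$ the answer is no for large $K$. The radial solution predicts an optimal exponent of order $K^{-1}$, and we prove that the true one is asymptotic to $N(N-1)^NK^{1-N}$. We also find the largest Hausdorff dimension of the set where a supersolution can blow up at a given rate, exactly in the plane and asymptotically in higher dimensions.
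\end{abstract}

\medskip
\noindent
\emph{2020 Mathematics Subject Classification}: 35J60, 35B45, 35B65, 31B15.

\medskip
\noindent
\emph{Keywords}: Pucci's operators; singular solutions; weak Harnack inequality; laminates; polar sets.

\section{Introduction}

This paper concerns the strength and the size of the singularities of nonnegative functions satisfying
\begin{equation}\label{main}
\M^-(D^2u)\leq 0\quad\hbox{ in } B_2\subset\R^N,\qquad N\geq2\,.
\end{equation}
Here $0<\lambda<\Lambda$, and Pucci's operators act on a symmetric matrix $X$ with eigenvalues $\mu_i$ by
$$
\M^-(X)=\lambda\sum_{\mu_i>0}\mu_i+\Lambda\sum_{\mu_i<0}\mu_i=\inf_{\lambda I\leq A\leq\Lambda I}{\rm tr}(AX)\,,\qquad \M^+(X)=-\M^-(-X)\,.
$$
Thus \eqref{main} is satisfied by the supersolutions of all equations ${\rm tr}(A(x)D^2u)=0$, or $F(D^2u)=0$ with $F(0)=0$, having these ellipticity constants. Only the ratio $K=\Lambda/\lambda>1$ matters, so we take $\lambda=1$ and $\Lambda=K$. By a \emph{supersolution} we mean a lower semicontinuous function with values in $(-\infty,+\infty]$, finite on a dense set, which satisfies $\M^-(D^2u)\leq0$ in the viscosity sense.

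Radial singularities are governed by the effective dimensions
$$
\tilde N_+=\frac{N-1}{K}+1\,,\qquad \Nm=K(N-1)+1\,.
$$
The fundamental solution of $\M^-$ is $\Phi(x)=|x|^{2-\Nm}$, and every positive radial supersolution in a punctured ball is $O(\Phi)$ at the origin. The same parameters describe the isolated singularities of solutions, see Labutin \cite{La1,La2} and, for general homogeneous operators, \cite{ASiS}. They also determine the classification, due to Birindelli, Demengel and Leoni \cite{BDL}, of the radial solutions of $\M^\pm(D^2u)+\mu|x|^{-2}u=u^p$. That paper ends by asking what happens without symmetry. We address the basic form of this question: can a non radial singularity be stronger than all the radial ones?

For $\M^+$ it cannot. If $\M^+(D^2u)\leq0$, then $u$ is $(K+1)$-superharmonic. When $\tilde N_+>2$ it is therefore locally in $L^q$ for all $q<N/(\tilde N_+-2)$, see \cite{Li}, just like $|x|^{2-\tilde N_+}$.

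For $\M^-$, the question is that of the optimal exponent in the weak Harnack inequality \cite{KS,Tr,CC}. This inequality says that, for some $q>0$, all nonnegative supersolutions in $B_2$ satisfy
\begin{equation}\label{WH}
\Big(\int_{B_1}u^q\,dx\Big)^{1/q}\leq C(N,K,q)\,\inf_{B_1}u\,.
\end{equation}
Let $\varepsilon(N,K)$ be the supremum of such $q$. Testing with $\Phi$ gives
\begin{equation}\label{radial}
\varepsilon(N,K)\leq\frac{N}{\Nm-2}=\frac{N}{K(N-1)-1}\,.
\end{equation}
If $K<\frac{N+1}{N-1}$, then $\Phi$ is locally integrable, and Landis' comparison with the potentials $\Phi*\chi_E$ gives equality in \eqref{radial}, see \cite{Lan}. For large $K$, Mooney \cite{Mo} obtained a lower bound for $\varepsilon$ which decays polynomially. We know of no earlier upper bound other than \eqref{radial}.

Two related exponents are better understood. The optimal exponent in the Aleksandrov--Bakelman--Pucci estimate was recently found by Chen, Trudinger and Wang \cite{CTW}, see also \cite{HW}. The integrability of the Hessian of bounded supersolutions was studied in \cite{ASS,Mo,NT}. In particular, Nascimento and Teixeira \cite{NT} found the optimal exponent in the plane, while the examples of \cite{Mo} show that radial functions are not extremal for the Hessian in higher dimensions. Such examples have large second derivatives at very small scales. They are bounded, so they give no information on $\varepsilon$.

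We set
$$
c_N=N(N-1)^N\,.
$$
The main result of the paper is the following.

\begin{theo}\label{th1}
\begin{enumerate}
\item Let $N=2$, or let $N=3$ and $K\leq4$. Then \eqref{WH} holds if and only if $q<N/(\Nm-2)$. Moreover, every nonnegative supersolution in $B_2$ satisfies
\begin{equation}\label{weak}
|\{u>t\}\cap B_1|\leq C(N,K)\Big(\frac{\inf_{B_1}u}{t}\Big)^{\frac N{\Nm-2}}\qquad\hbox{for all } t>0\,.
\end{equation}
In particular $\varepsilon(2,K)=2/(K-1)$ for every $K>1$.

\item Let $N\geq3$. There are $C$ and $K_0$, depending only on $N$, such that for $K\geq K_0$
\begin{equation}\label{asym}
\big(1-CK^{-1}\big)\frac{c_N}{K^{N-1}}\leq\varepsilon(N,K)\leq\big(1+CK^{-1/3}\big)\frac{c_N}{K^{N-1}}\,.
\end{equation}
Moreover, if $q$ is the right hand side of \eqref{asym}, there is a positive $u\in C^\infty(B_1\setminus\{0\})$ such that $\M^-(D^2u)\leq0$ in $B_1\setminus\{0\}$ and $u^q$ is not integrable near the origin.
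\end{enumerate}
\end{theo}

Hence for $N\geq3$ the radial prediction \eqref{radial} is too large by a factor of order $K^{N-2}$, even for isolated singularities.

Our second result measures the set on which a supersolution can be singular. For $\alpha\geq0$ let
$$
S_\alpha(u)=\Big\{x\in B_2:\ \lim_{y\to x}|y-x|^\alpha u(y)=+\infty\Big\}\,,\qquad d_\alpha(N,K)=\sup_u\ \dim S_\alpha(u)\,,
$$
where $\dim$ is the Hausdorff dimension and $u$ ranges over the nonnegative supersolutions in $B_2$. The set $S_0(u)$ is the polar set $\{u=+\infty\}$.

\begin{theo}\label{th2}
\begin{enumerate}
\item Let $N=2$, or let $N=3$ and $K\leq4$. Then
$$
d_\alpha(N,K)=N\Big(1-\frac{2+\alpha}{\Nm}\Big)\qquad\hbox{for } 0\leq\alpha<\Nm-2\,.
$$
In particular $d_0(2,K)=2(K-1)/(K+1)$.

\item Let $N\geq3$ and $\alpha\geq0$. Then, as $K\to\infty$,
$$
d_\alpha(N,K)=N-(2+\alpha)\,\frac{c_N}{K^{N-1}}\,\big(1+O(K^{-1/3})\big)\,.
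$$
\end{enumerate}
\end{theo}

The sets we construct are too thin to carry singular solutions of the equation with absorption.

\begin{coro}\label{cor}
Let $p>1$ and $\alpha=2/(p-1)$. There are compact sets $E\subset B_1$ such that every nonnegative classical solution of $\M^-(D^2u)=u^p$ in $B_2\setminus E$ is bounded near $E$, and whose dimension is
\begin{enumerate}
\item arbitrarily close to $d_\alpha(N,K)$, if $p>\Nm/(\Nm-2)$ and either $N=2$, or $N=3$ and $K\leq4$;
\item at least $N-\frac{2p}{p-1}\,c_NK^{1-N}(1+CK^{-1/3})$, if $N\geq3$ and $K\geq K_0(N,p)$.
\end{enumerate}
\end{coro}

Section 2 contains the estimates valid for all supersolutions. They come from a bound on the Hessian, proved by the method of \cite{Mo,NT}, and from a one-sided version of Haj\l asz's proof of the Sobolev inequality \cite{Ha}.

The main new ingredient is the construction in Section 3. If a nonnegative function has Hessian $-tI$ on a ball of radius $r$, its height there is at least of order $tr^2$. So we have to increase $tr^2$ while keeping as much volume as possible. A radial profile, as used in \cite{ASS}, multiplies $t$ by $e$ and hardly changes $r$, but it wastes a shell of relative volume about $1/K$. Staircase laminates, introduced in \cite{Fa} and developed in \cite{CFM}, can waste much less volume. However, they shrink $r$ so much that no height is gained.

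We use the radial profile to gain height, and a laminate only to turn the wasted shell back into balls. This can be done for all but a fraction of order $K^{2-N}$ of the shell, with radii at least $e^{-\sqrt K}r$. When the construction is iterated, a typical point falls in a shell only once in about $K$ generations. The loss of radius is then negligible compared with the growth of $t$.

Theorem \ref{th1} is proved in Section 4. Theorem \ref{th2} and Corollary \ref{cor} are proved in Section 5.

Some questions are left open. For $N\geq3$ and large $K$ we obtain the leading term of $\varepsilon(N,K)$, but not its exact value. We also do not know the ratio at which \eqref{radial} first becomes strict, nor whether the dimensions in Corollary \ref{cor} are the largest possible for that equation.

\section{Growth estimates}

In this Section constants may depend on $N$ and $K$, and on $s$ when an exponent $s$ is present. For $1\leq m\leq N-1$ and $0<s<1$, let
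$$
b_m=\frac{K(N-m)}m\,,\qquad P_m(z)=(1-z)^{N-m}(1+b_mz)^m\,,\qquad
J_m(s)=\int_0^1\frac{P_m(z)-1}{z^{s+1}}\,dz-\frac1s\,.
$$
The polynomial $P_m$ is log-concave on $[0,1)$, with $P_m'(0)>0$ and $P_m(1)=0$. Hence it increases up to a point $z_m\in(0,1)$ and then decreases. An integration by parts gives
$$
s\,z_m^s\,J_m(s)=\int_0^1(z_m/z)^sP_m'(z)\,dz\,.
$$
The right hand side increases strictly from $-1$ to $+\infty$ as $s$ goes from $0$ to $1$. So $J_m$ has a unique zero $s_m\in(0,1)$, and it is negative exactly on $(0,s_m)$. These numbers appear in \cite{NT}. We set
$$
s_*=\min_m s_m\,,\qquad q_*=\frac{Ns_*}{N-2s_*}\,.
$$

\begin{lemma}\label{alg}
\begin{enumerate}
\item One has $s_1=N/\Nm$. If $N\geq3$, then $s_2\geq s_1$ if and only if $K(N-2)^2\leq4$.
\item For $N\geq3$ one has $s_*=c_NK^{1-N}(1+O(K^{-1}))$ as $K\to\infty$.
\item If $X\geq-I$, $\M^-(X)\leq0$ and $0<\zeta\leq1$, then
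$$
\int_\zeta^1\frac{\det(I+zX)-1}{z^{s_*+1}}\,dz\leq\frac1{s_*}\,.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
The function $J_m$ is the analytic continuation of $\int_0^1z^{-s-1}P_m\,dz$ from $s<0$. Writing $1+b_mz=(1-z)+(1+b_m)z$ and using Euler's Beta integral, we get
$$
J_m(s)=\sum_{j=0}^m\binom mj(1+b_m)^j\,\frac{\Gamma(j-s)\,(N-j)!}{\Gamma(N+1-s)}\,.
$$
After division by the negative number $\Gamma(-s)N!/\Gamma(N+1-s)$, the functions $J_1$ and $J_2$ become
$$
1-\frac{\Nm\,s}N\qquad\hbox{and}\qquad 1-\frac{2(1+b_2)s}N-\frac{(1+b_2)^2s(1-s)}{N(N-1)}\,.
$$
At $s=N/\Nm$ the first expression vanishes and the second equals $K(K-1)\big(1-K(N-2)^2/4\big)/\Nm^2$. This proves 1.

Uniformly for $s\leq1/2$, the integral in the definition of $J_m$ is $O(K^{N-2})$ if $m\leq N-2$. For $m=N-1$ it equals
$$
\Big(\frac K{N-1}\Big)^{N-1}\frac1{(N-1-s)(N-s)}+O(K^{N-2})\,.
$$
So, for large $K$, the smallest zero is $s_{N-1}$, and it has the expansion stated in 2.

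Statement 3 is obvious if $X\leq0$. Otherwise $X$ has $m$ positive eigenvalues, with $1\leq m\leq N-1$. The other eigenvalues have mean $-\sigma$, with $0<\sigma\leq1$, and the positive ones have mean at most $b_m\sigma$. By the arithmetic-geometric mean inequality, $\det(I+zX)\leq P_m(\sigma z)$ for $0\leq z\leq1$. Hence, with $s=s_*$, the integral in 3 is at most
$$
\sigma^s\int_{\sigma\zeta}^\sigma\frac{P_m(z)-1}{z^{s+1}}\,dz\,.
$$
The function $P_m-1$ is first positive and then negative on $(0,1]$. If $P_m(\sigma\zeta)\leq1$, the last integral is nonpositive. If not, it only increases when its lower limit is replaced by $0$. Now the function
$$
\sigma\mapsto\int_0^\sigma\frac{P_m(z)-1}{z^{s+1}}\,dz-\frac{\sigma^{-s}}s
$$
has derivative $\sigma^{-s-1}P_m(\sigma)\geq0$ and takes the value $J_m(s_*)\leq0$ at $\sigma=1$. It is therefore nonpositive, which gives 3.
\end{proof}

In the next two propositions $v$ is a semiconcave function on $\R^N$ such that
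\begin{equation}\label{v}
\M^-(D^2v)\leq0\ \hbox{ a.e. in }\R^N,\qquad v(x)=\frac{3-|x|^2}2\ \hbox{ for } |x|\geq\sqrt3\,.
\end{equation}
The constants will not depend on the semiconcavity constant. We denote by $\Theta(x)\in[2,+\infty]$ the least $t\geq2$ for which there is $\xi\in\R^N$ with
\begin{equation}\label{touch}
v(y)\geq v(x)+\xi\cdot(y-x)-\frac t2|y-x|^2\qquad\hbox{for all } y\in\R^N.
\end{equation}
The first proposition is a version of the Hessian estimate of \cite{NT}. We include the proof because we need a bound which does not involve $\sup v$.

\begin{prop}\label{hess}
For all $T>0$ one has $|\{\Theta>T\}\cap B_2|\leq CT^{-s_*}$.
\end{prop}

\begin{proof}
Let $t\geq2$, let $A_t=\{\Theta\leq t\}\cap B_2$, and let $|\xi|<2(t-1)$. The function $v+t|x|^2/2-\xi\cdot x$ attains its minimum over $\R^N$ at some point $x$. If $|x|\geq2$, then $\xi=(t-1)x$, which is impossible. Hence $x\in A_t$.

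As usual for a semiconcave function, $v$ is differentiable on $A_t$ and $Dv$ is Lipschitz there. We have just seen that the image of $A_t$ under $x\mapsto Dv(x)+tx$ contains $B_{2(t-1)}$. The area formula gives
$$
\int_{B_2}\Big[\chi_{A_t}\det\Big(I+\frac{D^2v}t\Big)-1\Big]dx\geq\Big[\Big(1-\frac1t\Big)^N-1\Big]|B_2|\geq-\frac{N|B_2|}t\,.
$$
We may assume $T>2$. We multiply by $t^{s-1}$, where $s=s_*<1$, and integrate over $2<t<T$. The right hand side stays above $-C$. On the left, a point with $\Theta>T$ contributes $(2^s-T^s)/s$. At almost every other point, the matrix $X=D^2v/\Theta$ satisfies the assumptions of statement 3 in Lemma \ref{alg}. With $z=\Theta/t$, the contribution of such a point is
$$
\frac{2^s-\Theta^s}s+\Theta^s\int_{\Theta/T}^1\frac{\det(I+zX)-1}{z^{s+1}}\,dz\leq\frac{2^s}s\,.
$$
It follows that $T^s|\{\Theta>T\}\cap B_2|\leq C$.
\end{proof}

\begin{prop}\label{sob}
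One has $|\{v>t\}|\leq Ct^{-q_*}$ for all $t>0$. Moreover, for $0<s<s_*$ and $x\in B_1$,
\begin{equation}\label{riesz}
v^+(x)^s\leq C\int_{B_2}\frac{\Theta(y)^s}{|x-y|^{N-2s}}\,dy\,,\qquad\hbox{and}\qquad\int_{B_2}\Theta^s\,dy\leq C\,.
\end{equation}
\end{prop}

\begin{proof}
The linear term in \eqref{touch} is nonnegative on half of any ball centered at the contact point. Hence, for every measurable set $G$,
\begin{equation}\label{half}
|B_r(y)\setminus G|<\tfrac12|B_r|\quad\Longrightarrow\quad v(y)\leq\sup_Gv+\tfrac12\,\Theta(y)\,r^2\,.
\end{equation}

For $j\geq0$ let $G_j=\{\Theta\leq2^j\}\cup(\R^N\setminus B_2)$. Then $v<0$ on $G_0=\R^N\setminus B_2$, and $|\R^N\setminus G_j|\leq C2^{-js_*}$ by Proposition \ref{hess}. Taking for $r$ a large multiple of $2^{-js_*/N}$ in \eqref{half}, we get
$$
\sup_{G_{j+1}}v\leq\sup_{G_j}v+C\,2^{j(1-2s_*/N)}\,.
$$
Since $2s_*<N$, it follows that $v\leq C2^{j(1-2s_*/N)}$ outside a set of measure at most $C2^{-js_*}$. This is the first assertion.

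The second inequality in \eqref{riesz} follows from Proposition \ref{hess}. To prove the first one, let $r_j=2^{-j}$ and define
$$
a_j^s=\frac{2^{N+2}}{|B_{r_j}|}\int_{B_{r_j}(x)}\Theta^s\,dy\,,\qquad F_j=B_{r_j}(x)\cap\{\Theta\leq a_j\}\,.
$$
By Chebyshev's inequality, $|B_{r_j}(x)\setminus F_j|\leq\frac14|B_{r_{j+1}}|$. For $y\in F_{j+1}$ we have $B_{r_{j+1}}(y)\subset B_{r_j}(x)$, so \eqref{half} gives
$$
\sup_{F_{j+1}}v\leq\sup_{F_j}v+a_{j+1}r_{j+1}^2\,.
$$
If $y\in F_0$, then $v<0$ on $\partial B_4(y)$, and \eqref{touch} gives $v(y)\leq8a_0$. By the continuity of $v$ we conclude that $v(x)\leq8\sum_ja_jr_j^2$. Since $s<1$,
$$
v^+(x)^s\leq C\sum_{j\geq0}r_j^{2s-N}\int_{B_{r_j}(x)}\Theta^s\,dy\leq C\int_{B_1(x)}\frac{\Theta(y)^s}{|x-y|^{N-2s}}\,dy\,.
$$
\end{proof}

For a compact set $E$, let $\capa_\sigma(E)$ be the supremum of $\nu(E)$ over the nonnegative measures $\nu$ on $E$ such that $\int|x-y|^{-\sigma}d\nu(x)\leq1$ for all $y\in\R^N$.

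\begin{theo}\label{growth}
Let $u$ be a nonnegative supersolution in $B_2$, with $u\geq1$ on a compact set $E\subset B_1$. Then
$$
\inf_{B_1}u\geq c\,|E|^{1/q_*}\,,\qquad\hbox{and}\qquad\inf_{B_1}u\geq c\,\capa_{N-2s}(E)^{1/s}\quad\hbox{for } 0<s<s_*\,.
$$
\end{theo}

\begin{proof}
Assume $E\neq\emptyset$, and choose a finite union $E'$ of closed balls with $E\subset E'\subset B_1\cap\{u>1/2\}$. The open set $B_2\setminus E'$ satisfies the exterior sphere condition. By Perron's method \cite{CIL} there is $H\in C(\overline B_2)$ such that
$$
\M^-(D^2H)=0\ \hbox{ in } B_2\setminus E'\,,\qquad H=1\ \hbox{ on } E'\,,\qquad H=0\ \hbox{ on }\partial B_2\,.
$$
By comparison, $0\leq H\leq\min\{1,2u\}$. Since $H\leq1$, the function $H$ is a supersolution in the whole of $B_2$, and hence positive there. Define $L>0$ by $L\max_{\partial B_{3/2}}H=1/4$. The minimum principle and the Harnack inequality \cite[Theorem 4.3]{CC}, applied in $B_2\setminus\overline B_1$, give
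\begin{equation}\label{L}
2\inf_{B_1}u\geq\min_{\partial B_{3/2}}H\geq\frac cL\,.
\end{equation}

Let $\tilde H$ be an inf-convolution of $H$ with a small parameter. It is semiconcave, it is a supersolution in $B_{1.9}$, and it satisfies $0\leq\tilde H\leq H$ and $\tilde H\geq1/2$ on $E$. With $\psi=(3-|x|^2)/2$, we define
$$
v=L\tilde H\ \hbox{ in } B_{3/2}\,,\qquad v=\min\{L\tilde H,\psi\}\ \hbox{ in } B_2\setminus B_{3/2}\,,\qquad v=\psi\ \hbox{ in }\R^N\setminus B_2\,.
$$
On $\partial B_{3/2}$ we have $L\tilde H\leq1/4<\psi$, while $\psi\leq0$ for $|x|\geq\sqrt3$. Hence $v$ is semiconcave and satisfies \eqref{v}.

Since $v\geq L/2$ on $E$, Proposition \ref{sob} gives $|E|\leq CL^{-q_*}$. Integrating \eqref{riesz} against an admissible measure $\nu$, we also get $L^s\capa_{N-2s}(E)\leq C$. Both conclusions now follow from \eqref{L}.
\end{proof}

\section{Construction of supersolutions}

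Let $\Pi(x)=(1-|x|^2)/2$. A \emph{pattern} consists of a function $w$, finitely many disjoint closed balls $\overline B_{r_i}(x_i)\subset B_1$, called \emph{cells}, and numbers $t_i>0$, such that
$$
w-\Pi\in C_c^\infty(B_1)\,,\qquad\M^-(D^2w)\leq0\ \hbox{ in }\R^N,\qquad D^2w\leq-t_iI\ \hbox{ in } B_{r_i}(x_i)\,.
$$
By the minimum principle $w\geq0$ in $B_1$. By concavity in each cell, it follows that
\begin{equation}\label{height}
w(x)\geq\frac{t_i}2\big(r_i^2-|x-x_i|^2\big)\qquad\hbox{in } B_{r_i}(x_i)\,.
\end{equation}

Patterns can be composed. If $w'$ is a second pattern, with data $r_j'$ and $t_j'$, consider
\begin{equation}\label{comp}
w(x)+\sum_it_ir_i^2\,(w'-\Pi)\Big(\frac{x-x_i}{r_i}\Big)\,.
\end{equation}
In the $i$-th cell, the Hessian of this function is at most $t_i\,D^2w'((x-x_i)/r_i)$. So \eqref{comp} is a pattern, with radii $r_ir_j'$ and numbers $t_it_j'$. The \emph{iterates} of $w$ are defined by $w_1=w$ and by inserting $w$ in this way in all the cells of $w_k$ to get $w_{k+1}$.

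We say that a pair $(\beta,\gamma)$ of positive numbers is \emph{attainable} if, for arbitrarily large $T$, there is a pattern with
\begin{equation}\label{att}
t_i\geq T\quad\hbox{and}\quad r_i\geq T^{-\beta}\quad\hbox{for all } i\,,\qquad\sum_ir_i^N\geq T^{-\gamma}\,.
\end{equation}

We start with the radial patterns. For $0<a<1$ and $\omega\in C_c^\infty((a,1))$ with $0\leq\omega\leq\Nm$, let
$$
\phi(r)=\exp\Big(\int_r^1\omega(\varrho)\,\frac{d\varrho}\varrho\Big)\,,\qquad w_\omega(x)=\int_{|x|}^1r\,\phi(r)\,dr\,.
$$
Then
\begin{equation}\label{radhess}
D^2w_\omega(x)=\phi(|x|)\Big(\omega(|x|)\,\frac{x\otimes x}{|x|^2}-I\Big)\,.
\end{equation}
Since $\omega-1\leq K(N-1)$, the function $w_\omega$ is a pattern with the single cell $\overline B_a$ and the number $\phi(a)$. If $\omega=\Nm$ on $[2a,1/2]$, then $\phi(a)\geq(4a)^{-\Nm}$. Letting $a\to0$, we obtain the following.

\begin{prop}\label{radpair}
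The pair $(\beta,N\beta)$ is attainable for every $\beta>1/\Nm$.
\end{prop}

Non radial patterns can do much better.

\begin{theo}\label{pair}
Let $N\geq3$. There are $C$ and $K_0$, depending only on $N$, such that for $K\geq K_0$ the pair
$$
\beta=2K^{-1/3}\,,\qquad\gamma=\big(1+CK^{-1/3}\big)\,c_NK^{1-N}
$$
is attainable.
\end{theo}

In the rest of this Section $N\geq3$, the constants $c$ and $C$ depend only on $N$, and $K$ is large in terms of $N$. We fix
$$
h=K^{-1/3},\qquad\rho=1+h,\qquad b=\frac{(1-5h)K}{N-1},\qquad\kappa=\frac1{1+b},\qquad\delta=K^{-N-3},
$$
and we set $Y={\rm diag}(b,-1,\dots,-1)$. Let $\mathcal Z$ be the set of diagonal matrices $Z$ such that, for some $t\geq1$,
$$
\min_iZ_{ii}\leq-t\qquad\hbox{and}\qquad\max_iZ_{ii}\leq\rho\,b\,t\,.
$$
For such a matrix,
\begin{equation}\label{margin}
\M^-(Z+2hI)\leq t\big[(N-1)(\rho b+2h)-K(1-2h)\big]\leq2ht\,(N-1-K)\leq0\,.
\end{equation}

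We first split $Y$, one entry at a time and without leaving $\mathcal Z$, into matrices almost all of which are negative definite.

\begin{lemma}\label{mart}
There is a martingale $Z_0=Y,Z_1,\dots,Z_n$ of diagonal matrices, with $n\leq CK^{1/3}\log K$ and entries bounded by $K^C$, which has the following properties.
\begin{enumerate}
\item Given the past, each step either leaves the matrix unchanged, or moves one specified entry to one of two values. In the latter case both outcomes have probability at least $K^{-2}$, and the segment joining them lies in $\mathcal Z$.
\item The probability that $Z_n\leq-I$ is at least $1-(1+h)(N-1)\kappa^{N-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We proceed in rounds $l=1,2,\dots$. In each round the diagonal entries $1,\dots,N$ are updated in this order, using independent random choices. Before its update in round $l$, an entry has a value $z\in\{-\rho^{l-1},b\rho^{l-1}\}$. With probability $1/\rho$ it becomes $\rho z$. With probability $\vartheta=1-1/\rho$ it is \emph{refreshed}: it becomes $b\rho^l$ with probability $\kappa$, and $-\rho^l$ with probability $1-\kappa$. A refreshed entry has mean zero, so the entries are independent martingales.

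Let $l_0$ be the least integer such that $\rho^{-l_0}\leq\kappa$. We run $Nl_0$ rounds, that is $n=N^2l_0\leq CK^{1/3}\log K$ steps. The entries stay bounded by $b(\rho/\kappa)^N\leq K^C$. The martingale $Z_j$ is this process, stopped as soon as the number of positive entries equals $0$ or $N-1$.

Before stopping there are at least two negative entries. So in round $l$ some entry, other than the one being updated, is at most $-\rho^{l-1}$. All the entries are at most $b\rho^l$. Hence the segment joining the two outcomes lies in $\mathcal Z$. Each outcome has probability at least $\vartheta\kappa\geq K^{-2}$. This proves 1.

If $Z_n\leq-I$ fails, one of the following three events occurs for the unstopped process.

\smallskip
\noindent
\emph{(a) At some step before the first refreshment of entry $1$, the number of positive entries among $2,\dots,N$ rises from $N-3$ to $N-2$.}

Suppose this happens in round $l$, and put $y_l=1-\rho^{-l}$. Entry $1$ has not been refreshed, which has probability $\rho^{-l}$. There are $N-1$ choices for the entry which turns positive, and it does so with probability at most $\vartheta\kappa$. There are $N-2$ choices for the set of the other $N-3$ positive entries, and each of them is positive with probability at most $\kappa y_l$. Since $\vartheta\rho^{-l}=y_{l+1}-y_l$, the probability of (a) is at most
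$$
(N-1)(N-2)\kappa^{N-2}\sum_{l\geq1}y_l^{N-3}(y_{l+1}-y_l)\leq(N-1)\kappa^{N-2}\,.
$$
Here we compared the sum with $\int_0^1y^{N-3}dy$.

\smallskip
\noindent
\emph{(b) At some step there are $N-1$ positive entries, all of which have been refreshed.}

At a given step, a given entry is positive and has been refreshed with probability at most $\kappa$. So the probability of (b) is at most $nN\kappa^{N-1}$.

\smallskip
\noindent
\emph{(c) Some entry is positive at the end of each of the rounds $l_0,2l_0,\dots,Nl_0$.}

Whatever its current value, an entry is positive $l_0$ rounds later with probability at most $\rho^{-l_0}+\kappa\leq2\kappa$. So the probability of (c) is at most $(2N\kappa)^N$.

\smallskip
Since $n\kappa\leq CK^{-2/3}\log K=o(h)$, these three bounds give 2.
\end{proof}

Next we realize this martingale by Hessians. The construction is the usual one for laminates, but we have to keep track of the length scales.

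\begin{lemma}\label{cube}
Let $Q$ be an open cube of side $d$ with edges parallel to the axes. There are $\varphi\in C_c^\infty(Q)$ and finitely many disjoint closed balls in $Q$ such that
$$
\M^-(Y+hI+D^2\varphi)\leq0\ \hbox{ in } Q\,,\qquad Y+D^2\varphi\leq-I\ \hbox{ in the balls}\,.
$$
The balls have radii at least $d\exp(-CK^{1/3}\log^2K)$, and they cover $Q$ except for a fraction at most $(1+2h)(N-1)\kappa^{N-2}$ of its volume.
\end{lemma}

\begin{proof}
Consider first one step of the martingale. Suppose that it adds $a^+>0$ or $a^-<0$ to the $i$-th entry, with probabilities $\pi^+$ and $\pi^-$. Take the $1$-periodic function equal to $a^+$ on $(0,\pi^+)$ and to $a^-$ on $(\pi^+,1)$, and mollify it at scale $\delta$. The result has mean zero. Hence it equals $g''$ for a smooth periodic function $g$ with $|g|+|g'|\leq K^C$.

Let $\chi\in C_c^\infty((0,1)^N)$ satisfy $0\leq\chi\leq1$ and $|D^j\chi|\leq C\delta^{-j}$ for $j=1,2$, with $\chi=1$ on $[\delta,1-\delta]^N$. For $\eta>0$ put
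$$
\psi(x)=\eta^2g(x_i/\eta)\,\chi(x)\,.
$$
Then
$$
\big\|D^2\psi-\chi\,g''(x_i/\eta)\,e_i\otimes e_i\big\|\leq K^C\Big(\frac\eta\delta+\frac{\eta^2}{\delta^2}\Big)\,.
$$
We fix $\eta=K^{-C'}\leq\delta$, with $C'=C'(N)$ so large that the right hand side is at most $\delta$. Note that $\chi g''$ takes values in $[a^-,a^+]$.

Now cut the unit cube by a grid of mesh $\eta\delta$. For each sign, the grid cubes on which $D^2\psi\equiv a^\pm e_i\otimes e_i$ have total volume at least
$$
\pi^\pm-C\delta\geq(1-CK^{-N-1})\,\pi^\pm\,.
$$
After rescaling, the same construction is available in any cube with edges parallel to the axes.

We apply it in $Q$ for the first step of the martingale. In each of the resulting cubes we apply it for the corresponding second step, and so on, leaving a cube unchanged once the martingale has stopped. Let $\varphi$ be the sum of all the functions so obtained.

Each modification takes place in a cube where the current value of $Y+D^2\varphi$ is exactly a value of the martingale. So the errors do not accumulate, and $Y+D^2\varphi$ is everywhere within $\delta\leq h$ of $\mathcal Z$. By \eqref{margin}, $\M^-(Y+hI+D^2\varphi)\leq0$ in $Q$.

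To each path of the martingale there corresponds a family of cubes of side at least $d(\eta\delta)^n$. They fill a fraction of $Q$ at least equal to the probability of the path times
$$
(1-CK^{-N-1})^n\geq1-K^{-N}\,.
$$
We keep the cubes of the paths with $Z_n\leq-I$.

It remains to fill these cubes with balls. In a cube of side $d'$, take the concentric closed ball of radius $d'/3$. Divide the cube into equal cubes of side between $\delta d'/2$ and $\delta d'$, and keep those which do not meet the ball. This wastes a fraction at most $C\delta$ of the volume, and the cubes which are kept fill a fraction at most $1-c$. We repeat the operation in these cubes, $C\log K$ times in all. The balls then cover everything but a fraction $C\delta$, and their radii are at least $d'\exp(-C\log^2K)$.

The stated bounds now follow from Lemma \ref{mart}, since $K^{-N}+C\delta\leq h\kappa^{N-2}$.
\end{proof}

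\begin{proof}[Proof of Theorem \ref{pair}]
Let $a=e^{-\kappa}$. Choose $\omega\in C_c^\infty((a,1))$ with $0\leq\omega\leq1/\kappa$ and $\omega=1/\kappa$ on $[a+\delta,1-\delta]$. Since $1/\kappa\leq\Nm$, the function $w_\omega$ is a pattern. Moreover $1\leq\phi\leq e$ and $\log\phi(a)\geq1-C\delta/\kappa\geq1-h$.

In the shell $S=\{a+\delta<|x|<1-\delta\}$, formula \eqref{radhess} shows that $D^2w_\omega(x)=\phi(|x|)R_xYR_x^T$ for some rotation $R_x$, and that $|D^3w_\omega|\leq CK^2$. Consider the cubes of a grid of mesh $\delta$ which are contained in $S$. In such a cube, with center $z$, we have
$$
D^2w_\omega\leq\phi(|z|)\,R_z(Y+hI)R_z^T\,.
$$
We fill this cube, up to a fraction $C\delta$, with disjoint cubes of side $\delta^2$ whose edges are parallel to the columns of $R_z$. In each of these we add to $w_\omega$ the function $\phi(|z|)\,\varphi(R_z^Tx)$, where $\varphi$ is given by Lemma \ref{cube}.

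The resulting function $w$ is a smooth supersolution, and $D^2w\leq-(1-h)I$ in the balls provided by the lemma. So $w$ is a pattern. It has a central cell with
$$
r_0=e^{-\kappa}\,,\qquad t_0=e^{1-h}\,,
$$
and further cells with
$$
r_i\geq e^{-\sqrt K}\,,\qquad t_i=\tfrac12\qquad(i\geq1)\,.
$$
Since $1-a^N\leq N\kappa$, the total relative volume $V=\sum_{i\geq0}r_i^N$ satisfies
\begin{equation}\label{V}
1-V\leq N\kappa\,(1+2h)(N-1)\kappa^{N-2}+C\delta\leq(1+Ch)\,c_NK^{1-N}\,.
\end{equation}

Give the $i$-th cell the probability $\pi_i=r_i^N/V$. Then $\pi_0\geq1-N\kappa$, and therefore
$$
\sum_i\pi_i\log t_i\geq(1-N\kappa)(1-h)-N\kappa\log2>1-2h\,,\qquad
\sum_i\pi_i\log\frac1{r_i}\leq\kappa+N\kappa\sqrt K<h\,.
$$
The cells of the iterate $w_k$ are indexed by the words $(i_1,\dots,i_k)$. Such a cell has radius $r=\prod_jr_{i_j}$ and number $t=\prod_jt_{i_j}$, and $r^N=V^k\prod_j\pi_{i_j}$. By the law of large numbers, for large $k$ the cells with
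$$
t\geq T:=e^{(1-2h)k}\qquad\hbox{and}\qquad r\geq e^{-hk}\geq T^{-2h}
$$
satisfy $\sum r^N\geq V^k/2$. Discarding the other cells, we see that $(2h,\gamma)$ is attainable for every $\gamma>\log(1/V)/(1-2h)$. By \eqref{V}, this is the conclusion.
\end{proof}

\section{Proof of Theorem \ref{th1}}

Let $u$ be a nonnegative supersolution in $B_2$. We apply Theorem \ref{growth} to $u/t$ and to the compact subsets of $\{u>t\}\cap B_1$. For all $N$ and $K$ this gives
\begin{equation}\label{general}
|\{u>t\}\cap B_1|\leq C(N,K)\Big(\frac{\inf_{B_1}u}t\Big)^{q_*}\qquad\hbox{for all } t>0\,.
\end{equation}
Integrating in $t$, we obtain \eqref{WH} for every $q<q_*$. Hence $\varepsilon(N,K)\geq q_*$.

\subsection{Proof of 1.}

By statement 1 of Lemma \ref{alg}, in these cases $s_*=N/\Nm$, and so $q_*=N/(\Nm-2)$. Thus \eqref{general} is \eqref{weak}, and \eqref{WH} holds for $q<N/(\Nm-2)$. For the remaining values of $q$ it fails, because $\Phi\notin L^q(B_1)$.

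\hfill$\Box$

\subsection{Proof of 2.}

The lower bound in \eqref{asym} follows from $q_*\geq s_*$ and statement 2 of Lemma \ref{alg}.

For the upper bound, let $(\beta,\gamma)$ be the pair of Theorem \ref{pair}. If the constant $C$ in \eqref{asym} is large enough, the right hand side $q$ of \eqref{asym} satisfies $q(1-2\beta)>\gamma$. For a pattern satisfying \eqref{att}, inequality \eqref{height} gives
\begin{equation}\label{blow}
\int_{B_1}w^q\,dx\geq c\,T^q\sum_ir_i^{N+2q}\geq c\,T^{q(1-2\beta)-\gamma}\,,
\end{equation}
with $c$ independent of $T$. The right hand side tends to infinity with $T$. On the other hand, $w+2$ is a positive supersolution in $B_2$, and its infimum over $B_1$ equals $2$. Hence \eqref{WH} fails for $q$, and then for all larger exponents.

Finally, choose disjoint closed balls $\overline B_{\varrho_j}(y_j)\subset B_1\setminus\{0\}$ which shrink to the origin. By \eqref{blow} there are patterns $w^{(j)}$ with $\varrho_j^{N+2q}\int_{B_1}(w^{(j)})^q\,dx\geq1$. The function
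$$
u(x)=\Pi(x)+\sum_j\varrho_j^2\,\big(w^{(j)}-\Pi\big)\Big(\frac{x-y_j}{\varrho_j}\Big)
$$
is a smooth supersolution in $B_1\setminus\{0\}$. In the $j$-th ball it is the sum of $\varrho_j^2\,w^{(j)}((x-y_j)/\varrho_j)$ and of an affine function. This affine function equals $\Pi$ on the boundary of the ball, so it is positive inside. Hence $u>0$, and the integral of $u^q$ over each ball is at least $1$.

\hfill$\Box$

\begin{rema}
{\rm The bound $\varepsilon\geq q_*$ is not always an equality. For $N\geq4$, Lemma \ref{alg} gives $q_*<N/(\Nm-2)$ for every $K>1$. Yet Landis' argument, recalled in the Introduction, gives $\varepsilon=N/(\Nm-2)$ for $K<\frac{N+1}{N-1}$.}
\end{rema}

\section{Proof of Theorem \ref{th2}}

We first prove an upper and a lower bound for $d_\alpha$, both valid for all $N$ and $K$.

\begin{prop}\label{up}
If $0\leq\alpha<\Nm-2$, then $d_\alpha(N,K)\leq N-(2+\alpha)s_*$.
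\end{prop}

\begin{proof}
Let $u$ be a nonnegative supersolution and let $0<s<s_*$. Since $s_*\leq N/\Nm$, the number $N-(2+\alpha)s$ is positive. By covering and rescaling, it suffices to show that it bounds the dimension of $S_\alpha(u)\cap B_{1/2}$.

We note that $u=+\infty$ at every $x\in S_\alpha(u)$. Otherwise $u(x)+|y-x|^2$ would touch $u$ from below at $x$. We shall use Frostman's lemma \cite[Theorem 8.8]{Ma}: a Borel set of dimension larger than $d$ carries a nonzero compactly supported measure $\nu$ with $\nu(B_r(x))\leq r^d$ for all $x$ and $r$.

Let $\alpha=0$. We apply Theorem \ref{growth} to $u/t$ and let $t\to\infty$. This shows that $\capa_{N-2s}(E)=0$ for every compact subset $E$ of the Borel set $\{u=+\infty\}\cap B_1$. A Frostman measure with $d>N-2s$ has a bounded potential for the kernel $|x|^{2s-N}$. So the dimension is at most $N-2s$.

Let $\alpha>0$. The set $S_\alpha(u)\cap B_{1/2}$ is a countable union of sets $F$ with the following property: for some $r_0>0$, one has $u(y)\geq|y-x|^{-\alpha}$ whenever $x\in F$ and $|y-x|<r_0$. Suppose that $\dim\overline F>N-(2+\alpha)s$. Then $\overline F$ carries a Frostman measure $\nu$ with
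$$
N-(2+\alpha)s<d<N-2s\,.
$$
For small $r$, let $\nu_r$ be the convolution of $\nu$ with the uniform probability on $B_{r/2}$, and let $E_r$ be its support. Then $u\geq r^{-\alpha}$ on $E_r$. Moreover
$$
\nu_r(B_\varrho(x))\leq C\min\{\varrho^d,\varrho^Nr^{d-N}\}\,,\qquad\hbox{whence}\qquad\int\frac{d\nu_r(x)}{|x-y|^{N-2s}}\leq Cr^{d+2s-N}\,.
$$
Thus $\capa_{N-2s}(E_r)\geq c\,r^{N-2s-d}$, and Theorem \ref{growth} gives
$$
\Big(\inf_{B_1}u\Big)^s\geq c\,r^{N-(2+\alpha)s-d}\,.
$$
Letting $r\to0$, we reach a contradiction.
\end{proof}

\begin{prop}\label{low}
Let $(\beta,\gamma)$ be attainable, let $\alpha\geq0$ satisfy $(2+\alpha)\beta<1$, and let $0<d<N-(2+\alpha)\gamma$. Then there are $\alpha'>\alpha$, a compact set $E\subset B_1$ with $\dim E>d$, and a positive supersolution $U$ in $B_2$, smooth outside $E$, such that
\begin{equation}\label{U}
U(x)\geq c\,\dist(x,E)^{-\alpha'}\,.
\end{equation}
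In particular $E\subset S_\alpha(U)$, and $d_\alpha(N,K)\geq N-(2+\alpha)\gamma$.
\end{prop}

\begin{proof}
Fix $\alpha'>\alpha$ so close to $\alpha$ that the assumptions still hold for $\alpha'$. Take a pattern satisfying \eqref{att} with $T$ large, and let $r=T^{-1/(2+\alpha')}$. Then $r$ is much smaller than every $r_i$. So the cells contain $M\geq c\,T^{-\gamma}r^{-N}$ disjoint closed balls of radius $r$. We take these balls as the new cells, all with the number $T$, and we call $w$ the resulting pattern.

Let $E$ be the set of points which belong to a cell of every iterate $w_k$. It is a self-similar Cantor set of measure zero. By \cite[Theorem 4.14]{Ma}, for $T$ large,
$$
\dim E=\frac{\log M}{\log(1/r)}\geq N-(2+\alpha')\gamma-\frac C{\log T}>d\,.
$$
Near any point outside $E$ the sequence $w_k$ is eventually independent of $k$. Hence $U=2+\lim_kw_k$ is a smooth supersolution in $B_2\setminus E$, and $U\geq1/2$.

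Choose $\sigma<1$ such that $B_\sigma$ contains the support of $w-\Pi$ and all the cells of $w$. Let $\overline B_{r^k}(z)$ be a cell of $w_k$. For $j\geq k$ we have $w_j=w_k$ on $\partial B_{\sigma r^k}(z)$. By \eqref{height} and the minimum principle,
$$
w_j\geq\frac{1-\sigma^2}2\,T^kr^{2k}=\frac{1-\sigma^2}2\,r^{-k\alpha'}\qquad\hbox{in } B_{\sigma r^k}(z)\,.
$$
The balls $B_{\sigma r^k}(z)$ cover the $c\,r^k$-neighborhood of $E$, with $c>0$ independent of $k$. This gives \eqref{U}.

We finally set $U=+\infty$ on $E$. The extended function is lower semicontinuous and cannot be touched from below on $E$. So it is a supersolution in $B_2$.
\end{proof}

\subsection{Proof of 1.}

Here $s_*=N/\Nm$, so Proposition \ref{up} gives the upper bound. The lower bound follows from Propositions \ref{radpair} and \ref{low}, by letting $\beta$ decrease to $1/\Nm$.

\hfill$\Box$

\subsection{Proof of 2.}

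For $K$ large we have $\alpha<\Nm-2$, and the pair of Theorem \ref{pair} satisfies $(2+\alpha)\beta<1$ and $(2+\alpha)\gamma<N$. Propositions \ref{up} and \ref{low} give
$$
(2+\alpha)\,s_*\leq N-d_\alpha(N,K)\leq(2+\alpha)\,\gamma\,.
$$
We conclude by statement 2 of Lemma \ref{alg}.

\hfill$\Box$

\subsection{Proof of Corollary \ref{cor}}

Let $\alpha=2/(p-1)$. Then $2+\alpha=2p/(p-1)$, and the condition $p>\Nm/(\Nm-2)$ means $\alpha<\Nm-2$. We take $E$ and $U$ from Proposition \ref{low}, with the pairs used in the last two subsections. This gives the stated dimensions.

Let $u\geq0$ solve $\M^-(D^2u)=u^p$ in $B_2\setminus E$. Then $\Delta u\geq u^p$, so the Keller--Osserman estimate gives $u\leq C\dist(x,E)^{-\alpha}$ near $E$. By \eqref{U}, for every $\eta>0$ the function $u-\eta U$ tends to $-\infty$ at $E$. Moreover
$$
\M^+\big(D^2(u-\eta U)\big)\geq\M^-(D^2u)-\eta\,\M^-(D^2U)\geq0\qquad\hbox{in } B_1\setminus E\,.
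$$
The maximum principle gives $u-\eta U\leq\max_{\partial B_1}u$ in $B_1\setminus E$, and we let $\eta\to0$.

\hfill$\Box$

\end{document}
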